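# Stability of uniformly rotating supermassive stars up to break-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study uniformly rotating equilibria of the Euler–Poisson system with adiabatic exponent $4/3$. Modulo scaling, the equilibria issuing from the Lane–Emden star form a single curve, parametrized by the mass. The curve has no bifurcation and ends at break-up, where gravity and the centrifugal force balance on the equator. We prove that every rotating star on it, including those at break-up, is secularly stable and is linearly stable to general three-dimensional perturbations. Conditional nonlinear stability to axi-symmetric perturbations follows. For this family, stability had been proved only for slow rotation and axi-symmetric perturbations.

## 1 Introduction

In Newtonian theory, a star supported by radiation pressure is governed by the Euler–Poisson system
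$$
\begin{cases}\rho_t+\nabla\cdot(\rho v)=0,\\ \rho(v_t+v\cdot\nabla v)+\nabla P=\rho\nabla U,\qquad P=\tfrac14\rho^{4/3},\\ -\Delta U=\rho,\qquad U\to0\ \text{ as }|x|\to\infty,\end{cases}\tag{1.1}
$$
for the density $\rho\ge0$ and the velocity $v$ in $\mathbb R^3$. Any law $P=A\rho^{4/3}$ and any gravitational constant reduce to (1.1) by a change of units. We write $K=(-\Delta)^{-1}$ and use cylindrical coordinates $(r,\theta,z)$.

By a *star* we mean a pair $(\rho,\omega)$ with $\omega\ge0$ and the following properties. The density $\rho\not\equiv0$ is a continuous, nonnegative, compactly supported function of $(r,z)$, even in $z$, and for some constant $c$,
$$
\rho=u^3\ \text{ in }\Omega=\{\rho>0\},\qquad u=U+\tfrac12\omega^2r^2-c,\qquad U=K\rho.\tag{1.2}
$$
With $v=\omega r\mathbf e_\theta$, this is a steady solution of (1.1). The function $u$ is defined on $\mathbb R^3$ and vanishes on $\partial\Omega$, so $c>0$. The star is *regular* if $\nabla u\neq0$ on $\partial\Omega$. It is *at break-up* if $\partial_ru(R_*,0)=0$, where $R_*$ is the equatorial radius.

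Let $M=\int\rho$ and $I=\int r^2\rho$. The scaling
$$
\rho\mapsto\alpha^3\rho(\alpha x),\qquad\omega^2\mapsto\alpha^3\omega^2\tag{1.3}
$$
maps stars to stars, preserves $M$ and multiplies $I$ by $\alpha^{-2}$. The spherical star with $\omega=0$ is the Lane–Emden star [3], whose mass we call $M_0$. Because of (1.3) it is only neutrally stable, so stability is decided by the rotation.

These stars are the standard model of supermassive stars, which are expected to spin up to break-up as they contract [2]. Jeans [9] argued that a sufficiently compressible star reaches break-up before its sequence of equilibria bifurcates. The computations of James [7] placed the threshold at the adiabatic exponent $\gamma\approx2.24$. Two questions arise for (1.1). Does the sequence of uniformly rotating stars reach break-up without a fold or a bifurcation? Is it stable all the way?

Slowly rotating stars were constructed by the implicit function theorem in [10, 6, 8]. Rapidly rotating stars were obtained by minimization [1] and by global continuation [14], for rotation laws other than the uniform one. Luo and Smoller [13] proved conditional stability of energy minimizers. Building on [12], Lin and Wang [11] reduced axi-symmetric spectral stability to the sign of a quadratic form, and Cheng, Lin and Wang [4] did the same for viscous stars.

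For uniform rotation and $\gamma=4/3$, these signs are known when $\omega$ is small. In that regime Wang proved axi-symmetric spectral stability with a cubic bound on the growth [15], and conditional nonlinear stability [16]. Rapid rotation is listed as open in [15, Section 6.4], where the possibility of bifurcation is raised.

We answer both questions affirmatively.

**Theorem 1.1.** *There exist $M_*\in(M_0,\infty)$ and a $C^1$ curve $M\mapsto(\rho_M,\omega_M^2)$, $M\in[M_0,M_*)$, of regular stars with mass $M$ and $I=1$, such that:*

*i) the curve starts at the Lane–Emden star, and $\omega_M$ is strictly increasing;*

*ii) no other uniformly rotating equilibria with $I=1$ and center of mass at the origin, symmetric or not, bifurcate from it (see Lemma 4.1);*

*iii) every sequence $M_j\uparrow M_*$ has a subsequence along which $(\rho_{M_j},\omega_{M_j})$ converges uniformly to a star at break-up.*

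Let $\mathcal C$ consist of the stars with $M>M_0$ on this curve, the limits in iii), and all their rescalings. For a given star, put $q=3u^2\mathbf 1_\Omega$ and
$$
X=L^2(\Omega,q^{-1}dx),\qquad Y=L^2(\Omega,\rho\,dx)^3,\qquad L=q^{-1}-K.
$$
No symmetry is imposed on these spaces. The second variation of the energy at fixed mass and total angular momentum is
$$
S(\sigma)=\langle L\sigma,\sigma\rangle+\frac{\omega^2}{I}\Big(\int r^2\sigma\Big)^2,\qquad\sigma\in X.
$$
Its positivity is called secular stability. In the rotating frame, the linearization of (1.1) is
$$
\sigma_t=-\nabla\cdot(\rho v),\qquad v_t=-2\omega\,\mathbf e_z\times v-\nabla L\sigma.\tag{1.4}
$$

**Theorem 1.2.** *For each star in $\mathcal C$ there are $\delta,C>0$ with the following properties.*

*i) $S(\sigma)\ge\delta\|\sigma\|_X^2$ for all $\sigma\in X$ with $\int\sigma=0$ and $\int x\sigma=0$.*

*ii) System (1.4) generates a $C^0$ group on $X\times Y$, and*
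$$
\|(\sigma,v)(t)\|_{X\times Y}\le C\big(\|(\sigma,v)(0)\|_{X\times Y}+|t|\,|\Pi(0)|\big),\qquad t\in\mathbb R,\tag{1.5}
$$
*where $\Pi=\int\rho v+\omega\,\mathbf e_z\times\int x\sigma$ is the linear momentum of the perturbation.*

The last term in (1.5) is the uniform drift of the center of mass, and it cannot be removed.

For the nonlinear problem we use the solutions of [16, Definition 4.2]. These are axi-symmetric weak solutions $(\tilde\rho,\tilde v)$ of finite energy, with density continuous in time as a distribution and energy at most its initial value. At all times they have the same mass as the star, and the same distribution of $rv_\theta$ with respect to mass. With $\rho_a=\rho(r,z-a)$, set
$$
d(t)=\inf_{a\in\mathbb R}\Big(\|\tilde\rho(t)-\rho_a\|_{L^1\cap L^{4/3}}+\|\sqrt{\tilde\rho}\,\tilde v(t)-\sqrt{\rho_a}\,\omega r\mathbf e_\theta\|_{L^2}\Big).
$$

**Corollary 1.1.** *For each star in $\mathcal C$ and each $\varepsilon>0$, every such solution with $d(0)$ small enough satisfies $d(t)<\varepsilon$ as long as it exists.*

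The difficulty is that a rapidly rotating star is neither explicit nor close to a sphere. We replace perturbation theory by the pointwise bound $q\le20(1+|x|^2)^{-2}$, which holds after rescaling. The right side is the potential associated with the Plummer model, whose spectrum is explicit [5]. The bound leaves room for only four non-positive directions of $L$ at fixed mass, and translations and dilation account for all four. The use of the dilation at $\gamma=4/3$ is due to Wang [15].

The main work is to show that the bound improves itself, from $20$ to $19.7$, so that it propagates along the curve. Derivatives of $U$ with respect to $r^2$ and $z^2$ solve Poisson equations in higher dimensions, a classical fact from axially symmetric potential theory [17]. We use the maximum principle there to close a system of ordinary differential inequalities on the equatorial plane. This system stays under control up to break-up.

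We treat only $\gamma=4/3$, and we make no claim about equilibria that are not connected to the sphere.

Section 2 derives stability from the pointwise bound, and Section 3 improves the bound. Both theorems are proved in Section 4, and the corollary in Section 5. We write $R=|x|$ and $p=(1+R^2)^{-1}$.

## 2 Stability under a pointwise bound

Since $u$ vanishes on $\partial\Omega$, a bootstrap in (1.2) gives $\rho\in C^{2,1}(\mathbb R^3)$ and $U\in C^4(\mathbb R^3)$ for every star, regular or not. The norms are controlled by $\sup\rho$, $\omega$ and the size of the support.

**Definition 2.1.** A star satisfies (H) if $q\le20p^2$ in $\mathbb R^3$, the circle $\{r=1,z=0\}$ lies in $\Omega$, and $\partial_r(ru)=0$ on that circle. A star is *admissible* if one of its rescalings satisfies (H).

In this section we prove the conclusions of Theorem 1.2 for all admissible stars with $\omega>0$. By scaling we may assume (H).

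### 2.1 Coercivity

Let $X_0=\{\sigma\in X:\int\sigma=0\}$ and
$$
X_+=\Big\{\sigma\in X_0:\ \int p\,\sigma=0,\ \int x\,p^{3/2}\sigma=0\Big\}.
$$

**Lemma 2.1.** *If $\sigma\in X_+$, then $\langle L\sigma,\sigma\rangle\ge\frac16\|\sigma\|_X^2$.*

*Proof.* For a homogeneous harmonic polynomial $H$ of degree $n$,
$$
-\Delta(Hp^j)=Hp^2\big[4j(j+1)p^j+2j(2n+1-2j)p^{j-1}\big].\tag{2.1}
$$
Take $j\in\{0,1,\dots\}$ if $n=0$, and $j\in n+\frac12+\{0,1,\dots\}$ if $n\ge1$. On these functions, $-p^{-2}\Delta$ is triangular and is symmetric in $L^2(p^2dx)$. Their span is dense by the Weierstrass theorem. So $L^2(p^2dx)$ has an orthonormal basis of eigenfunctions $e_i$, with eigenvalues $\lambda_i$ of the form $4j(j+1)$.

The eigenvalues below $24$ are $0$, $8$ and $15$. Their eigenfunctions span the same space as $1$, $p$ and the components of $xp^{3/2}$. If $\lambda_i>0$, then $\int p^2e_i=0$ and $K(p^2e_i)=(e_i-e_i(\infty))/\lambda_i$. The form $\langle K\cdot,\cdot\rangle$ is bounded on $L^2(p^{-2}dx)\subset L^{6/5}$. Expanding $\sigma/p^2$ in the basis therefore gives
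$$
\langle K\sigma,\sigma\rangle=\sum_{\lambda_i\ge24}\lambda_i^{-1}\Big(\int\sigma e_i\Big)^2\le\frac1{24}\int\frac{\sigma^2}{p^2}\le\frac56\|\sigma\|_X^2.\qquad\blacksquare
$$

Now let $X_1=\{\sigma\in X_0:\int r^2\sigma=0,\ \int x\sigma=0\}$.

**Proposition 2.1.** *For an admissible star, $L$ is coercive on $X_1$. If $\omega>0$, then Theorem 1.2 i) holds.*

*Proof.* The functions $\partial_i\rho$ and $\sigma_0=-\nabla\cdot(\rho x)=-q(u+x\cdot\nabla u)$ belong to $X_0$. Since $K\sigma_0=-U-x\cdot\nabla U$, equation (1.2) gives
$$
L\sigma_0=c-\tfrac32\omega^2r^2,\qquad L\partial_1\rho=\omega^2x_1,\qquad L\partial_2\rho=\omega^2x_2,\qquad L\partial_3\rho=0.\tag{2.2}
$$
Moreover,
$$
\int r^2\sigma_0=2I,\qquad\int x\sigma_0=0,\qquad\int r^2\partial_i\rho=0,\qquad\int x_j\partial_i\rho=-M\delta_{ij}.
$$
Let $N$ be the span of these four functions. Then $X_0=N\oplus X_1$, and the two summands are orthogonal for $\langle L\cdot,\cdot\rangle$. On $N$ the form is diagonal, with entries $-3\omega^2I,\ -\omega^2M,\ -\omega^2M,\ 0$.

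By Lemma 2.1, $N\cap X_+=\{0\}$. Since $X_+$ has codimension at most four in $X_0$, we also have $X_0=N\oplus X_+$. Write $\sigma\in X_1$ as $\nu+\sigma_+$ with $\nu\in N$ and $\sigma_+\in X_+$. Then
$$
\tfrac16\|\sigma_+\|_X^2\le\langle L\sigma_+,\sigma_+\rangle=\langle L\sigma,\sigma\rangle+\langle L\nu,\nu\rangle\le\langle L\sigma,\sigma\rangle.
$$
The bounded projection onto $X_1$ along $N$ maps $\sigma_+$ to $\sigma$. This proves coercivity on $X_1$.

If $\sigma\in X_0$ and $\int x\sigma=0$, then $\sigma=a\sigma_0+\sigma_1$ with $a\in\mathbb R$ and $\sigma_1\in X_1$. Hence
$$
S(\sigma)=(-3+4)\,\omega^2Ia^2+\langle L\sigma_1,\sigma_1\rangle,
$$
which is coercive when $\omega>0$. $\blacksquare$

### 2.2 The linearized Euler–Poisson system

**Proposition 2.2.** *Theorem 1.2 ii) holds for every admissible star with $\omega>0$.*

*Proof.* Let $T$ be the gradient, as a closed operator from $L^2(\Omega,q\,dx)$ to $Y$ with maximal domain. We interpret $-q^{-1}\nabla\cdot(\rho v)$ as $T^*v$. With $\phi=\sigma/q$, system (1.4) reads
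$$
\phi_t=T^*v,\qquad v_t=-T\phi+\nabla K(q\phi)-2\omega\,\mathbf e_z\times v.
$$
The generator is a bounded perturbation of a skew-adjoint operator, so it generates a $C^0$ group. By density, it suffices to prove (1.5) for data in its domain.

For such data, $L\sigma$ lies in the domain of $T$. It follows that $\mathcal E=\|v\|_Y^2+\langle L\sigma,\sigma\rangle$ is conserved. For a polynomial $f$ and an affine vector field $Z$,
$$
\frac d{dt}\int f\sigma=\int\rho v\cdot\nabla f,\qquad\frac d{dt}\int\rho v\cdot Z=-2\omega\int\rho(\mathbf e_z\times v)\cdot Z+\langle L\sigma,\nabla\cdot(\rho Z)\rangle.
$$
To justify the integration by parts in the second identity, insert a cutoff depending on $u/\epsilon$. The error is at most $C\int_{\{u<2\epsilon\}}q|L\sigma|$, which tends to zero.

Taking $f=1$, $f=r^2$ and $Z=\mathbf e_z\times x$, we see that $\int\sigma$ and
$$
j=\int\rho v\cdot(\mathbf e_z\times x)+\omega\int r^2\sigma
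$$
are conserved. Next take $f$ linear and $Z$ constant, and use (2.2). For $\bar x=\int x\sigma$ we obtain
$$
\Pi_t=-\omega\,\mathbf e_z\times\Pi,\qquad\bar x_t=\Pi-\omega\,\mathbf e_z\times\bar x.
$$
Thus $|\bar x(t)|\le|\bar x(0)|+|t||\Pi(0)|$.

By Cauchy–Schwarz, $\|v\|_Y^2\ge I^{-1}(j-\omega\int r^2\sigma)^2$, so $\mathcal E\ge S(\sigma)-C|j|\|\sigma\|_X$. Proposition 2.1 and Young's inequality give
$$
\|\sigma\|_X^2\le C\Big(|\mathcal E|+j^2+\Big|\int\sigma\Big|^2+|\bar x|^2\Big).
$$
Together with $\|v\|_Y^2\le\mathcal E+C\|\sigma\|_X^2$, this proves (1.5). $\blacksquare$

## 3 Improvement of the pointwise bound

Throughout this section the star satisfies (H).

### 3.1 Signs of the derivatives in $r^2$ and $z^2$

Put $s=r^2$, $\tau=z^2$ and $\mathcal D=\partial_s-\partial_\tau$. At fixed $R$, the operator $\mathcal D$ differentiates toward the equator. Since $U$ is $C^4$ and is even in $r$ and in $z$, the functions $U$, $u$ and $\rho$ are $C^2$ in $(s,\tau)\in[0,\infty)^2$. Let $w=\mathcal DU$, so that $\mathcal Du=w+\omega^2/2$.

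**Lemma 3.1.** *Everywhere,*
$$
U_{ss}\ge0,\qquad w\ge0,\qquad w_s\le0,\qquad\mathcal Dw\ge0.\tag{3.1}
$$
*In $\Omega$ we have $u_s<0$, $u_\tau\le u_s-\omega^2/2$ and $u(x)\le u(|x|,0)$. The set $\Omega$ is connected, lies in the ball of radius $R_*$, and meets $\{z=0\}$ in the disc of that radius.*

*Proof.* Regard a function of $(s,\tau)$ as a function on $\mathbb R^k\times\mathbb R^l$, where $s$ and $\tau$ are the squared lengths of the two components. The Laplacian becomes
$$
\Delta_{k,l}=4s\partial_s^2+2k\partial_s+4\tau\partial_\tau^2+2l\partial_\tau.
$$
It satisfies $\partial_s\Delta_{k,l}=\Delta_{k+2,l}\partial_s$ and $\mathcal D\Delta_{k,l}=\Delta_{k+2,l+2}\mathcal D$. So the Newtonian potentials $K_{k,l}$ obey
$$
\partial_sK_{k,l}F=K_{k+2,l}\partial_sF,\qquad\mathcal DK_{k,l}F=K_{k+2,l+2}\mathcal DF.
$$
For smooth $F$ of compact support, this follows from uniqueness of decaying solutions. It extends by approximation to $F\in C_c^1([0,\infty)^2)$. Starting from $U=K_{2,1}\rho$ and writing $q_1=6u\mathbf 1_\Omega\ge0$, we get
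$$
\begin{aligned}U_{ss}&=K_{6,1}\big(qU_{ss}+q_1u_s^2\big),&w&=K_{4,3}\big(qw+\tfrac12\omega^2q\big),\\ w_s&=K_{6,3}\big(qw_s+q_1u_s\mathcal Du\big),&\mathcal Dw&=K_{6,5}\big(q\mathcal Dw+q_1(\mathcal Du)^2\big).\end{aligned}\tag{3.2}
$$

Suppose that $\phi=K_{k,l}(q\phi+F)$, where $k+l\ge7$ and $F\ge0$ is bounded with compact support. By (H) we have $R^2q\le5$, while the constant in Hardy's inequality is at least $25/4$. Testing with the negative part $\phi_-$ gives
$$
\int|\nabla\phi_-|^2\le\int q\phi_-^2\le\tfrac45\int|\nabla\phi_-|^2.
$$
Thus $\phi\ge0$. This proves $U_{ss}\ge0$, $w\ge0$ and $\mathcal Dw\ge0$.

For fixed $\tau$, the function $u$ is convex in $s$, positive in $\Omega$ and zero on $\partial\Omega$. So each nonempty horizontal section of $\Omega$ is an interval $[0,s_1)$, on which $u_s<0$. The third equation in (3.2) now gives $w_s\le0$.

Finally, $\mathcal Du\ge\omega^2/2$ gives the bound on $u_\tau$. It also shows that $u$ does not decrease along a meridian of a sphere traversed toward the equator. If such a path starts in $\Omega$, it stays in $\Omega$. The remaining claims follow. $\blacksquare$

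### 3.2 Equations on the equatorial plane

We now restrict all functions to $z=0$, and a prime denotes $d/dR$. Define
$$
g=\omega^2+2w,\qquad h=2\omega^2+g,\qquad b=-\frac{u'}R,\qquad\beta=-\frac{b'}R,\qquad\chi=-\frac{g'}R.
$$
By Lemma 3.1,
$$
h\ge3\omega^2,\qquad\beta=4U_{ss}\ge0,\qquad\chi=-4w_s\ge0,\qquad b>0\ \text{ on }[0,R_*).
$$

On $\tau=0$, the operator $\Delta_{k,l}$ equals the radial Laplacian in dimension $k+l$ minus $2l\mathcal D$. Applied to $U$, this gives
$$
u''+\frac2Ru'=h-u^3\qquad(0<R\le R_*).\tag{3.3}
$$
By (3.2), $w$ is $C^2$ on $\mathbb R^7$. Since $\mathcal Dw\ge0$, the same observation gives
$$
(R^6g')'\ge-R^6qg\qquad(R>0),\qquad g(\infty)=\omega^2.\tag{3.4}
$$
Rewriting (3.3) and differentiating it, we also have
$$
3b-R^2\beta=u^3-h,\qquad R\beta'=3u^2b-5\beta-\chi.\tag{3.5}
$$

**Lemma 3.2.** *Let $\psi=1+\frac{10}3p+10p^2$. Then $g\le\omega^2\psi$ and $(Rh)'\ge0$.*

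*Proof.* Formula (2.1) with $n=2$ gives
$$
-R^{-6}(R^6\psi')'=20p^2+\tfrac{200}3p^3+240p^4\ge20p^2\psi\ge q\psi.
$$
By (3.4), $R^6(g'\psi-g\psi')$ is nondecreasing, and it vanishes at $R=0$. So $g/\psi$ is nondecreasing, with limit $\omega^2$. Hence $g\le\omega^2\psi$, which implies $g/\psi\le h/(\psi+2)$. Therefore
$$
-Rh'\le-R\psi'\,\frac g\psi\le\frac{-R\psi'}{\psi+2}\,h.
$$
The last fraction is less than one, because
$$
3(\psi+2+R\psi')=9-10p-70p^2+120p^3=(2p-1)^2(30p+8)+18p^2-8p+1>0.\qquad\blacksquare
$$

### 3.3 The improved bound

Let $y=Ru$ and $m=y(1)$. By (H), $y'(1)=0$ and $m^2\le5/3$.

**Proposition 3.1.** *We have $y''(1)<0$ and*
$$
q\le19.7\,p^2\ \text{ in }\mathbb R^3,\qquad m>1,\qquad\omega^2\le\tfrac2{75}m^3,\qquad1+\sqrt{6/5}\le R_*\le e^4.
$$

*Proof.* **Step 1: the angular velocity.** By (3.3), $y''=Rh-y^3/R^2$. The function
$$
E=\tfrac12y'^2+\frac{y^4}{4R^2}-Rhy
$$
satisfies $E'=-y^4/(2R^3)-(Rh)'y<0$ and $E(R_*)\ge0$. So $E>0$ on $(0,R_*)$. At any critical point of $y$ in this interval we thus have $y^3/R^2>4Rh$, and hence $y''<0$. It follows that $y'>0$ on $(0,1)$ and $y'<0$ on $(1,R_*)$.

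On $[1,R_*]$ we use $\eta=y/m\in[0,1]$ as the variable. Since $y''\ge-m^3$, we have $1-\eta\le\frac56(R-1)^2$. This gives the lower bound for $R_*$, and also $R\ge1+\sqrt{1-\eta}$. With $A=y^3/R^2$, the equation for $y$ yields
$$
\frac{y'^2}{2m}=\int_\eta^1(A-Rh)\,d\tilde\eta.\tag{3.6}
$$
Taking $\eta=0$, we find
$$
\int_0^1Rh\,d\eta\le\int_0^1A\,d\eta.\tag{3.7}
$$
The left side is at least $3\omega^2\int_0^1(1+\sqrt{1-\eta})\,d\eta=5\omega^2$. The right side is at most
$$
m^3\int_0^1\frac{\eta^3\,d\eta}{(1+\sqrt{1-\eta})^2}=m^3\int_0^1\eta\big(1-\sqrt{1-\eta}\big)^2d\eta=\frac2{15}m^3.
$$
Thus $\omega^2\le\frac2{75}m^3$.

**Step 2: the interval $[0,1]$.** Here $V=R^2b/u\le1$ because $y'\ge0$, and $b\ge b(1)=m$. Lemma 3.2 and Step 1 give
$$
g\le\tfrac{43}3\cdot\tfrac2{75}m^3\le\tfrac{86}{135}m<b.
$$

Let $W=R^6(g'b-gb')=R^7(g\beta-\chi b)$. By (3.4) and (3.5),
$$
W'\ge R^6g(2\beta-\chi)=R^6g\Big(2-\frac gb\Big)\beta+\frac g{Rb}W\ge\frac g{Rb}W.
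$$
On a maximal interval where $W<0$ we would have $RW'\ge W$. Then $W/R$ would be nondecreasing, while tending to zero at the left endpoint, which is impossible. So $W\ge0$.

Consequently $\chi b\le g\beta$, and both $g/b$ and $h/b$ are nondecreasing. Since $2+\psi(1)=43/6$,
$$
\frac hb\le\frac{43}6\cdot\frac2{75}m^2\le\frac{43}{135}<\frac13\qquad\text{on }[0,1].\tag{3.8}
$$

Now consider $\vartheta=u\beta/b^2=d\ln b/d\ln u$, which is continuous and nonnegative on $[0,1]$. By (3.5),
$$
R\vartheta'=9+\frac{3h}b-5\vartheta-\frac{u\chi}{b^2}+2V\vartheta(\vartheta-2),\qquad0\le\frac{u\chi}{b^2}\le\vartheta\,\frac hb.\tag{3.9}
$$
Where $\vartheta\le3/2$, this gives $R\vartheta'\ge(3-\vartheta)(3-2\vartheta)$. If $\vartheta(R_0)<3/2$ for some $R_0>0$, then $R\vartheta'$ is bounded below by a positive constant on $(0,R_0)$. This contradicts the boundedness of $\vartheta$, so $\vartheta\ge3/2$.

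For the same reason, the right side of the equation in (3.9) vanishes at $R=0$. By (3.8), $\vartheta(0)<2$. Also by (3.8), $\vartheta'<0$ at any point where $\vartheta=2$. Hence $\vartheta<2$ on $[0,1]$.

It follows that $(u/m)^{3/2}\le b/m\le(u/m)^2$. Integrating $u'=-Rb$ from $R$ to $1$, we obtain
$$
\Big(1-\frac{1-R^2}4\Big)^{-2}\le\frac um\le2p\qquad\text{on }[0,1].\tag{3.10}
$$

Write $\langle F\rangle=3\int_0^1FR^2dR$. Integration of (3.3) gives $3m=\langle u^3\rangle-\langle h\rangle$. For $k=1,2,3,4$, the averages $\langle(1-R^2)^k\rangle$ equal $\frac25,\frac8{35},\frac{16}{105},\frac{128}{1155}$. Keeping five terms of the binomial series in (3.10), we get
$$
\langle u^3\rangle\ge\Big(1+\frac35+\frac3{10}+\frac2{15}+\frac3{55}\Big)m^3>2.087\,m^3.
$$
Since $\langle p\rangle=3-\frac{3\pi}4$, $\langle p^2\rangle=\frac{3\pi}8-\frac34$ and $\langle p^3\rangle=\frac{3\pi}{32}$, we also have
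$$
0\le\langle h\rangle\le\Big(\frac{11}2+\frac{5\pi}4\Big)\omega^2<0.252\,m^3,\qquad\langle u^3\rangle\le\frac{3\pi}4m^3.
$$
Therefore
$$
4/\pi\le m^2\le1.635.\tag{3.11}
$$

**Step 3: the interval $[1,R_*]$.** By Lemma 3.2, $Rh$ is a nonincreasing function of $\eta$. Together with (3.7), this gives $\int_\eta^1Rh\le(1-\eta)\int_0^1A$. We insert this in (3.6) and use that $R$ decreases as $\eta$ increases:
$$
\frac{y'^2}{2m}\ge\eta\int_\eta^1A-(1-\eta)\int_0^\eta A\ge\frac{m^3}{4R^2}\big[\eta(1-\eta^4)-(1-\eta)\eta^4\big].
$$
With $\xi=\ln R$ and $\kappa=\sqrt3\,m/2$, it follows that
$$
\Big(\frac{d\eta}{d\xi}\Big)^2\ge\frac{m^2}2\eta(1-\eta^3)\ge\kappa^2\eta^2(1-\eta^2).
$$
The first inequality and (3.11) give
$$
\ln R_*\le\frac{\sqrt2}m\int_0^1\frac{d\eta}{\sqrt{\eta(1-\eta)}}=\frac{\sqrt2\,\pi}m<4.
$$
The second gives $\eta\le\operatorname{sech}\kappa\xi$.

If $\kappa\ge1$, then $y^2\le1.635\operatorname{sech}^2\xi$. If $\kappa<1$, then $m^2<4/3$ and $\kappa\ge\sqrt{3/\pi}>0.977$. In that case
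$$
y^2\le\tfrac43e^{2(1-\kappa)\xi}\operatorname{sech}^2\xi\le\tfrac43e^{0.184}\operatorname{sech}^2\xi<1.635\operatorname{sech}^2\xi.
$$
Since $\operatorname{sech}\xi=2Rp$, in both cases $3u^2\le19.62\,p^2$ on $[1,R_*]$. By (3.10) and (3.11), the same bound holds on $[0,1]$. Lemma 3.1 extends it from the equatorial plane to all of $\Omega$. $\blacksquare$

**Lemma 3.3.** *The Lane–Emden star is admissible.*

*Proof.* Scale it so that $y$ has its maximum at $R=1$. Here $g=h=\chi=0$ and $b>0$, and (3.5) gives $\beta\ge0$. In the proof of the bound on $q$ above, the inequality $m^2\le5/3$ was used only to estimate $\omega$, $g$ and $h$, which now vanish. So that proof applies and gives $q\le19.7p^2$. $\blacksquare$

## 4 Continuation to break-up

We first describe all equilibria near a regular admissible star $(\rho^0,\omega^0)$. Denote its data by $u^0,c^0,\Omega^0,M^0,I^0$. Choose a bounded open set $\mathcal O\supset\overline{\Omega^0}$, axi-symmetric and even in $z$, such that $u^0<0$ on $\overline{\mathcal O}\setminus\overline{\Omega^0}$. For $u\in C(\overline{\mathcal O})$, not necessarily symmetric, put $\rho=u_+^3\mathbf 1_{\mathcal O}$.

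**Lemma 4.1.** *For $(M,I)$ near $(M^0,I^0)$, the system*
$$
u=K\rho+\tfrac12\lambda r^2-c,\qquad\int\rho=M,\qquad\int r^2\rho=I,\qquad\int x\rho=0\tag{4.1}
$$
*has exactly one solution $(u,\lambda,c)\in C(\overline{\mathcal O})\times\mathbb R^2$ near $(u^0,(\omega^0)^2,c^0)$. It is $C^1$ in $(M,I)$. When $\lambda\ge0$, it defines a regular admissible star with $\omega^2=\lambda$, and $\partial_M\lambda=c/I$.*

*Proof.* On $C(\overline{\mathcal O})\times\mathbb R\times\mathbb R\times\mathbb R^3$, consider the $C^1$ map
$$
\mathcal F(u,\lambda,c,a)=\Big(u-K\rho-\tfrac12\lambda r^2+c-a\cdot x,\ \int\rho,\ \int r^2\rho,\ \int x\rho\Big).
$$
Its derivative at the given star, with $a=0$, is a compact perturbation of the identity. Let $(\dot u,\dot\lambda,\dot c,\dot a)$ be in the kernel. Then $\sigma=q\dot u\in X_1$, and
$$
L\sigma=\tfrac12\dot\lambda r^2-\dot c+\dot a\cdot x\quad\text{in }\Omega^0.
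$$
So $\langle L\sigma,\sigma\rangle=0$, and Proposition 2.1 gives $\sigma=0$. Hence $\dot\lambda$, $\dot c$ and $\dot a$ vanish, and then so does $\dot u$.

By the inverse function theorem, $\mathcal F=(0,M,I,0)$ has a unique nearby solution. Uniqueness makes it invariant under rotations about the axis and under $z\mapsto-z$. In particular $a=0$.

By (4.1), $u$ is close to $u^0$ in $C^2(\overline{\mathcal O})$, so we obtain a regular star when $\lambda\ge0$. To see that it is admissible, rescale so that $\rho^0$ satisfies (H). By Proposition 3.1, the critical point of $ru^0(r,0)$ at $r=1$ is nondegenerate, so it persists. A rescaling close to the identity moves it back to $r=1$. The bound $q^0\le19.7p^2$ then gives $q\le20p^2$.

Finally, $\sigma=\partial_M\rho$ satisfies
$$
\int\sigma=1,\qquad\int r^2\sigma=0,\qquad L\sigma=\tfrac12r^2\partial_M\lambda-\partial_Mc.
$$
By (2.2) and the symmetry of $L$, we get $I\,\partial_M\lambda=\langle L\sigma,\sigma_0\rangle=\langle L\sigma_0,\sigma\rangle=c$. $\blacksquare$

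*Proof of Theorem 1.1.* The Lane–Emden star is regular, and it is admissible by Lemma 3.3. Scale it to $I=1$ and apply Lemma 4.1. Since $\partial_M\lambda=c>0$, we obtain a maximal $C^1$ curve of regular admissible stars with $I=1$, defined on an interval $[M_0,M_*)$. It satisfies i) and ii). The mass of an admissible star is at most $(20/3)^{3/2}\int p^3$, so $M_*<\infty$.

Let $M_j\uparrow M_*$, and rescale the corresponding stars to satisfy (H). By Proposition 3.1, their densities, supports and angular velocities are uniformly bounded, and $u_j(1,0)>1$. So the densities are bounded in $C^{2,1}$. Along a subsequence, $\rho_j$ and $u_j$ converge in $C^2_{\rm loc}$, and the limit is a star satisfying (H).

The moment of inertia of the limit is positive and finite. Thus the scaling factors converge as well, and we can undo the rescaling. We obtain an admissible limit $(\rho,\omega)$ with mass $M_*$, $I=1$ and $\omega>0$.

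Suppose that this limit is regular, and choose $\mathcal O$ as above. For large $j$, the set $\{u_j>0\}\cap\mathcal O$ is connected and has compact closure in $\mathcal O$. It and $\Omega_j$ are both components of $\{u_j>0\}$ containing the origin, so they coincide. Hence $\rho_{M_j}$ lies on the local curve through $\rho$ given by Lemma 4.1. By local uniqueness, the two curves agree on $[M_j,M_*)$. This extends our curve beyond $M_*$, contradicting maximality.

So $\nabla u$ vanishes somewhere on $\partial\Omega$. By Lemma 3.1, $u_\tau\le-\omega^2/2$ on $\overline\Omega$, so $\partial_zu=2zu_\tau\ne0$ there unless $z=0$. The only boundary points with $z=0$ are those with $r=R_*$. Hence $\partial_ru(R_*,0)=0$, which proves iii). $\blacksquare$

*Proof of Theorem 1.2.* The preceding proof shows that every star in $\mathcal C$ is admissible and has $\omega>0$. Propositions 2.1 and 2.2 apply. $\blacksquare$

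**Remark 4.1.** Proposition 3.1 and (3.10) give $\omega^2\le\frac2{75}(\frac34)^6\rho(0)$ on $\mathcal C$. In physical units this reads $\omega^2/(2\pi G\rho(0))<0.0095$. The value computed numerically at break-up is about $0.004$ [7].

## 5 Nonlinear stability

In this section we verify the hypotheses of a theorem of Wang, which we first state in our units. For axi-symmetric $f$, let $\mu_f(r)$ be the integral of $f$ over the cylinder of radius $r$. Define $\ell$ on $[0,M]$ by $\ell(\mu_\rho(r))=\omega^2r^4$ for $0\le r\le R_*$.

**Theorem 5.1** ([16, Theorem 1.2]). *Let $\rho\in C_c^1$ and $\partial_z\rho\in X$. The conclusion of Corollary 1.1 holds under the following assumptions.*

*a) $\ell\in C[0,M]\cap C^1(0,M)$, $\ell(0)=0$, $\ell'>0$, and $\ell'(\mu)\le C\mu$ near $0$.*

*b) For some $\lambda_0<0$, the function*
$$
W_0=\rho^{1/3}-U+\int_r^\infty\ell(\mu_\rho(\tilde r))\,\tilde r^{-3}d\tilde r-\lambda_0
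$$
*vanishes in $\Omega$ and is nonnegative outside.*

*c) On the axi-symmetric $\sigma\in X_0$ for which it is finite, the form*
$$
Q(\sigma)=\langle L\sigma,\sigma\rangle+\int_0^{R_*}\ell'(\mu_\rho)\,\mu_\sigma^2\,r^{-3}dr
$$
*is nonnegative, and it vanishes exactly on the span of $\partial_z\rho$.*

The form $Q$ is the reduced functional of Lin and Wang [11]. The distance in [16] also contains the difference of the internal energies. Here that term is controlled by the $L^{4/3}$ norm.

*Proof of Corollary 1.1.* Rescale so that (H) holds. By Lemma 3.1, $\mu_\rho'(r)/r$ is continuous and positive on $[0,R_*)$. Since $\ell'(\mu_\rho)=4\omega^2r^3/\mu_\rho'$, condition a) holds.

For axi-symmetric $\sigma\in X_0$, integration by parts and Cauchy–Schwarz give
$$
\Big(\int r^2\sigma\Big)^2=4\Big(\int_0^{R_*}r\mu_\sigma\,dr\Big)^2\le4I\int_0^{R_*}\frac{\mu_\sigma^2}{\mu_\rho'}\,dr.
$$
Thus $Q\ge S$. Adding a multiple of $\partial_z\rho$ to $\sigma$ changes neither form, and it lets us arrange $\int x\sigma=0$. So c) follows from Theorem 1.2 i).

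For b), take $\lambda_0=\omega^2R_*^2-c$. In the cylinder $r\le R_*$ we then have $W_0=\rho^{1/3}-u$. By Lemma 3.1, $\rho$ is nonincreasing in $|z|$, and hence so is $U$. This gives the required sign of $W_0$ in the cylinder.

For $r\ge R_*$ we have $W_0(r,z)\ge W_0(r,0)$. Moreover $W_0(R_*,0)=0$, and $W_0\to-\lambda_0$ as $r\to\infty$. So it remains to show that
$$
\partial_rW_0(r,0)=-U'(r)-\omega^2R_*^4r^{-3}>0\qquad(r>R_*).\tag{5.1}
$$

By Proposition 3.1, $p(R_*)<0.19$, so $\psi(R_*)<2$. Lemma 3.2 then gives $2w(R_*)\le\omega^2$. For $R\ge R_*$ we have $(R^6w')'\ge0$ by (3.4), and the maximum principle yields $2w\le\omega^2(R_*/R)^5$. In the same range, $(R^2U')'=2R^2w$. Also $-U'(R_*)\ge\omega^2R_*$, because $u'(R_*)\le0$. Integrating from $R_*$, we find
$$
-R^2U'\ge\frac{\omega^2R_*^3}2\Big(1+\frac{R_*^2}{R^2}\Big)>\frac{\omega^2R_*^4}R\qquad(R>R_*).
$$
This is (5.1), and Theorem 5.1 applies. $\blacksquare$
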